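\documentclass{amsart}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\Q}{\ensuremath{\mathbb{Q}}}
\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\PP}{\ensuremath{\mathbb{P}}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tens}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tw}[1]{\langle #1 \rangle}
\newcommand{\pp}[1]{\par\vspace{6pt}{\bf (#1)}}

\begin{document}

\title[Nefness of adjoint tensor bundles]{Nefness of adjoint twists of
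tensor bundles on smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $L$ be an ample divisor on a smooth projective $n$-fold $X$ over \C.
  We ask for which $c$ a given tensor bundle of $X$ becomes nef after a twist
  by $cK_X+mL$, with $m$ independent of $X$ and $L$. We find the infimum of
  these $c$ for every irreducible tensor bundle. In all dimensions
  $n\geq 2$ it equals $1$ for the bundles $\Omega^p_X$, $0<p<n$, and $2$ for
  the tangent bundle. The proof extends an inequality of Nakayama and Ando
  from exceptional curves to arbitrary curves. The examples of \S 3 show that,
  up to lower order terms, this inequality is the only restriction on the
  normal bundle of a smooth rational curve.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\subsection*{Contents}

\begin{enumerate}
  \item[0.] Introduction
  \item[1.] Weighted jets along a curve
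  \item[2.] Uniform bounds
  \item[3.] Examples
\end{enumerate}

\subsection*{Notations}

\begin{tabbing}
99\=999999999999\=9999999999999999999999999999\kill
  \>$f:C\to X$ \> a \emph{curve in $X$}: a non-constant map from a smooth
                  projective curve \\
  \>$D\cdot C$ \> the degree of $f^*D$ \\
  \>$\mu(E)$   \> the slope $\deg E/\rk E$ of a vector bundle on $C$ \\
  \>$E\tw{D}$  \> the vector bundle $E$ twisted by the \Q-divisor $D$
                  (see (2.1)) \\
  \>$\Sch^\lambda E$ \> the Schur functor of weight
        $\lambda=(\lambda_1\geq\dots\geq\lambda_n)\in\Z^n$ \\
  \>$\eps(M;x)$ \> the Seshadri constant of $M$ at $x$ \\
\end{tabbing}


\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq2$, and let
$L$ be an ample divisor on $X$. The adjoint divisor $K_X+(n+1)L$ is always nef
(\cite{fuj}). The canonical bundle is just one of the tensor bundles
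$\Sch^\lambda\Omega_X$, and one would like a statement of the same kind for the
others:
\emph{
  \begin{enumerate}
    \item[(1)] For which $c$ is $T_X\tw{cK_X+mL}$ nef, with $m$ independent of
               $(X,L)$?
    \item[(2)] What is the answer for $\Omega^p_X$, and for
               $\Sch^\lambda\Omega_X$ in general?
  \end{enumerate}
}
A twist as in (1) measures the cost of differentiating a section, or of
attenuating the singularities of a metric. It enters in this way in Demailly's
work on very ampleness, \cite{dem93}.

The usual way to get such twists is through an embedding. If $H$ is very ample,
then $\Omega_X^p((p+1)H)$ is globally generated, as a quotient of the
corresponding bundle on projective space. For $p=n-1$ this bundle is
$T_X(K_X+nH)$. By the theorems of Demailly and Siu (\cite{dem93},
\cite{dem96}, \cite{siu}) we can take $H=2K_X+mL$, with $m$ depending only on
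$n$. This gives $c=2p+2$ for $\Omega^p_X$ and $c=2n+1$ for $T_X$. Fujita's very
ampleness conjecture, which is open for $n\geq3$, would lower these values to
$p+1$ and $n+1$.

We show that the true values are smaller still, and that they depend neither on
$p$ nor on $n$.

\begin{Theorem}
  Fix $n\geq2$, a weight $\lambda=(\lambda_1\geq\dots\geq\lambda_n)\in\Z^n$,
  and $c\in\Q$.
  \begin{enumerate}
    \item[{\bf 1.}] If $c>\lambda_1-2\lambda_n$, there is an effectively
      computable $m=m(n,\lambda,c)$ such that
      $\Sch^\lambda\Omega_X\tw{cK_X+mL}$ is nef for every smooth projective
      $n$-fold $X$ and every ample divisor $L$ on $X$.
    \item[{\bf 2.}] If $c<\lambda_1-2\lambda_n$, there is no such $m$.
  \end{enumerate}
  In particular, the threshold is $1$ for $\Omega^p_X$ $(0<p<n)$, and it is $2$
  for $T_X$.
\end{Theorem}

The first part follows from an inequality on curves.

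\begin{Theorem}
  Let $X$ and $L$ be as above. Let $D$ be one of the following \Q-divisors:
  \begin{enumerate}
    \item[(0.1)] $D=\left(1+\frac1k\right)K_X+41^nk^{n-1}L$, where $k\geq1$ is
                 any integer;
    \item[(0.2)] $D=K_X+(2n+2)L$, provided that $|L|$ is base-point-free or
                 that $n=2$.
  \end{enumerate}
  Then for every curve $f:C\to X$ and every subbundle $F\subset f^*T_X$ we have
  \[
    \deg F\leq D\cdot C .
  \]
  Moreover, $\Omega^p_X\tw{D}$ and $(\bigwedge^pT_X)\tw{D+K_X}$ are nef for all
  $p$.
\end{Theorem}

In case (0.2) equality holds for $X=\PP^n$, $L$ a hyperplane, and $F=f^*T_X$.
In case (0.1) we may choose $k$ according to the curve:

\begin{Corollary}
  Let $f:C\to X$ be a curve, and put $\kappa=\max\{1,(K_X\cdot C)/(L\cdot C)\}$.
  Then the degree of every subbundle of $f^*T_X$ is at most
  \[
    K_X\cdot C+82^n\,\kappa^{1-1/n}\,(L\cdot C).
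  \]
  The same bound holds for $h^0(C,f^*T_X)-n$.
\end{Corollary}

Note that the genus of $C$ does not appear. Theorem 1 leaves one value of $c$
undecided, namely $c=\lambda_1-2\lambda_n$. By (0.2), this value is admissible
on surfaces, and in all dimensions if we consider only base-point-free $L$. We
do not know whether it is admissible for arbitrary ample $L$ when $n\geq3$.

\vspace{6pt}

The closest earlier results that we know are those of Nakayama \cite{nak} and
Ando \cite{ando}. They study smooth curves which can be contracted to a point,
and they show that the negative part of the normal bundle must then outweigh
twice its positive part. For instance, if such a curve is rational with normal
bundle $\Ocal(a)\oplus\Ocal(-b)$ and $a>0$, then $b>2a$. The idea of filtering
a neighborhood of the curve with weights $1$ and $2$ comes from their work.

Our curves need not be contractible, smooth or rigid. We filter instead a
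neighborhood of the graph of $f$ in $C\times X$, and we use sections of an ample
\Q-divisor with large Seshadri constant in place of the functions supplied by a
contraction. Demailly's theorem on jets provides such a \Q-divisor with an
arbitrarily small coefficient of $K_X$. Positivity of bundles of jets and
differential operators was used to bound degrees of Fano varieties by Ran and
Clemens, \cite{rc}. The case $F=f^*T_X$ of Proposition 4 below contains the
known inequality $\eps(-K_X;x)\leq n+1$ for Fano manifolds, \cite{bs}.

\vspace{6pt}

In \S 1 we prove the inequality on curves in terms of Seshadri constants.
Theorem~2, Corollary 3 and the first part of Theorem 1 are deduced in \S 2.
In \S 3 we prove the second part of Theorem 1, and we construct rational curves
of degree $1$ with prescribed normal bundle.


\section{Weighted jets along a curve}

{\bf (1.1)} A line bundle $N$ \emph{generates $r$-jets} at $x\in X$ if the map
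$H^0(X,N)\to N\tens\Ocal_X/\MM_x^{r+1}$ is surjective. Let $s(N;x)$ be the
largest such $r$. We use the following facts about an ample divisor $M$.

{\bf (1.1.1)} (\cite[Theorem 5.1.17]{laz}) We have
$\eps(M;x)=\lim_{j\to\infty}s(jM;x)/j>0$. Taking products of sections gives
$s(jM;x)\geq j\,s(M;x)$, and hence $\eps(M;x)\geq s(M;x)$.

{\bf (1.1.2)} (\cite[Example 5.1.18]{laz}) If $|M|$ is base-point-free, then
$\eps(M;x)\geq1$ for all $x$.

{\bf (1.1.3)} (\cite{el}) If $n=2$, then $\eps(M;x)\geq1$ for all but countably
many $x$.

\begin{Proposition}
  Let $f:C\to X$ be a curve, $x$ a point of $f(C)$, and $M$ an ample divisor on
  $X$. Then every subbundle $F\subset f^*T_X$ satisfies
  \[
    \deg F\leq K_X\cdot C+\frac{2n+2}{\eps(M;x)}\,M\cdot C .
  \]
\end{Proposition}

\noindent{\bf Proof of Proposition 4.}

\pp{1.2} Put $p=\rk F$ and $d=\deg F$. Let $G\subset f^*\Omega_X$ be the
annihilator of $F$. Then
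\begin{equation*}
  0\lra G\lra f^*\Omega_X\lra F^\vee\lra0 \tag{1.2.1}
\end{equation*}
is exact, with $\deg F^\vee=-d$ and $\deg G=K_X\cdot C+d$.

Let $\I$ be the ideal of the graph of $f$ in $C\times X$, and let $\pi_C,\pi_X$
be the projections. The graph is a section of the smooth morphism $\pi_C$, and
$\I/\I^2\cong f^*\Omega_X$. For $r\geq1$ and a line bundle $N$ on $X$, put
\[
  \Pcal=\pi_{C*}(\Ocal_{C\times X}/\I^{r+1}),\qquad
  \Pcal(N)=\pi_{C*}(\pi_X^*N\tens\Ocal_{C\times X}/\I^{r+1}).
\]
Thus $\Pcal$ is a sheaf of $\Ocal_C$-algebras with an ideal
$\MM=\pi_{C*}(\I/\I^{r+1})$, such that $\Pcal/\MM=\Ocal_C$ and
$\MM/\MM^2=f^*\Omega_X$. The sheaf $\Pcal(N)$ is an invertible $\Pcal$-module,
and $\Pcal(N)/\MM\Pcal(N)=f^*N$. As a vector bundle on $C$, it has fiber
$N\tens\Ocal_X/\MM_{f(t)}^{r+1}$ at $t\in C$.

\pp{1.3} On a small open set $U\subset C$, choose sections
$u=(u_1,\dots,u_p)$ and $v=(v_1,\dots,v_{n-p})$ of $\MM$, such that $v$ lifts a
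frame of $G$ and $u$ maps to a frame of $F^\vee$. Then
\[
  \Pcal|_U=\Ocal_U[u,v]/(u,v)^{r+1}.
\]
Give the monomial $u^\alpha v^\beta$ the weight $|\alpha|+2|\beta|$. Let
$W^i\subset\Pcal|_U$ be the $\Ocal_U$-span of the monomials of weight $\geq i$.
Then $W^0=\Pcal|_U$, $W^1=\MM|_U$, and $W^iW^j\subset W^{i+j}$.

\vspace{4pt}

{\bf (1.3.1) Claim:} The $W^i$ do not depend on the choice of $u$ and $v$, so
they are defined on all of $C$. For $i\leq r$, the sheaf $W^i/W^{i+1}$ is a
vector bundle. It has a filtration whose successive quotients are
\[
  \Sym^aF^\vee\tens\Sym^bG,\qquad a+2b=i.
\]

\emph{Proof of (1.3.1):} Let $u',v'$ be another choice. The class of $v'$
modulo $\MM^2$ lies in $G$, so $v'$ has no term linear in $u$. Therefore
\begin{equation*}
  u'\equiv Au \pmod{W^2},\qquad v'\equiv Bv+Q(u)\pmod{W^3}. \tag{1.3.2}
\end{equation*}
Here $A$ and $B$ are the matrices of the changes of frame of $F^\vee$ and $G$,
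and $Q$ is a vector of quadratic forms. Hence a monomial of weight $\geq i$ in
$u',v'$ lies in $W^i$. By symmetry the two filtrations agree.

A monomial of weight $i\leq r$ has degree $\leq r$. Thus the monomials of weight
$i$ form a frame of $W^i/W^{i+1}$ on $U$. By (1.3.2), in $W^i/W^{i+1}$ we have
\[
  u'^\alpha v'^\beta=(Au)^\alpha(Bv)^\beta+
  (\text{terms of degree $<|\beta|$ in $v$}).
\]
So the span of the monomials with $|\beta|\leq b$ is a well defined subbundle of
$W^i/W^{i+1}$. Its quotient by the span of those with $|\beta|<b$ has the
transition matrices of $\Sym^{i-2b}F^\vee\tens\Sym^bG$. \qed

\pp{1.4} Let $\Qcal_r=\Pcal/W^{r+1}$. We compute its slope for large $r$.
Assume first that $0<p<n$. The bundle $\Sym^aF^\vee\tens\Sym^bG$ has slope
$a\,\mu(F^\vee)+b\,\mu(G)$, and its rank is the number of pairs $(\alpha,\beta)$
with $|\alpha|=a$ and $|\beta|=b$. By (1.3.1), $\mu(\Qcal_r)$ is therefore the
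average of
\[
  |\alpha|\,\mu(F^\vee)+|\beta|\,\mu(G)
\]
over the lattice points of $r\Sigma$, where
\[
  \Sigma=\{(\alpha,\beta)\in\mathbb{R}_{\geq0}^{p}\times
      \mathbb{R}_{\geq0}^{n-p} : |\alpha|+2|\beta|\leq1\}.
\]
The vertices of $\Sigma$ are $0$, the first $p$ unit vectors, and the halves of
the last $n-p$ unit vectors. At its barycenter we thus have $|\alpha|=p/(n+1)$
and $|\beta|=(n-p)/(2n+2)$. Passing to the limit in the Riemann sums, we get
\begin{equation*}
  \lim_{r\to\infty}\frac{\mu(\Qcal_r)}{r}
  =\frac{\deg F^\vee}{n+1}+\frac{\deg G}{2n+2}
  =\frac{K_X\cdot C-d}{2n+2}. \tag{1.4.1}
\end{equation*}
If $p=0$ or $p=n$, one group of variables is absent, the corresponding bundle
is zero, and (1.4.1) holds by the same computation.

\pp{1.5} Let $\Qcal_r(N)=\Pcal(N)/W^{r+1}\Pcal(N)$. Since
$\MM W^i\subset W^{i+1}$, this bundle is filtered with quotients
$(W^i/W^{i+1})\tens f^*N$, $0\leq i\leq r$. Hence
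\[
  \mu(\Qcal_r(N))=\mu(\Qcal_r)+N\cdot C.
\]

Write $x=f(t)$, and assume that $N$ generates $r$-jets at $x$. Then the composite
\[
  H^0(X,N)\tens\Ocal_C\lra\Pcal(N)\lra\Qcal_r(N)
\]
is surjective at $t$. So $\det\Qcal_r(N)$ has a nonzero section, and
\begin{equation*}
  \mu(\Qcal_r)+N\cdot C\geq0. \tag{1.5.1}
\end{equation*}

Apply (1.5.1) with $N=jM$ and $r=s(jM;x)$, divide by $r$, and let $j\to\infty$.
By (1.1.1) and (1.4.1),
\[
  \frac{K_X\cdot C-d}{2n+2}+\frac{M\cdot C}{\eps(M;x)}\geq0 .
\]
This proves Proposition 4. \qed

\begin{Remark}
  A ratio of weights larger than $2$ would give a stronger inequality. It is
  the term $Q(u)$ in (1.3.2) that prevents this, since the filtration would then
  depend on the choice of $v$. The examples in \S 3 show that the obstruction is
  real.
\end{Remark}


\section{Uniform bounds}

{\bf (2.1)} Let $E$ be a vector bundle and $D$ a \Q-divisor on $X$. Then
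$E\tw{D}$ is nef if and only if $\deg A+D\cdot C\geq0$ for every curve
$f:C\to X$ and every quotient line bundle $A$ of $f^*E$. Quotients and tensor
products of nef \Q-twisted bundles are nef; the twists add under tensor product.
On a curve, tensor products and exterior powers of semistable bundles are
semistable. For these facts see \cite[\S\S 6.1, 6.2, 6.4]{laz}.

Seshadri constants of ample divisors can be arbitrarily small (Miranda's example,
\cite[Example 5.2.1]{laz}), so taking $M=L$ in Proposition 4 does not give a
uniform bound. We use the following result instead.

\vspace{4pt}

{\bf (2.1.1) Theorem} (Demailly, \cite{dem96}){\bf .} \emph{Let $L$ be an ample
divisor on a smooth complex projective $n$-fold $X$, and let $s\geq1$. Then
$2K_X+mL$ generates $s$-jets at every point of $X$ for}
\[
  m\geq m_s:=2+\binom{3n+2s-1}{n}.
\]

\noindent{\bf Proof of Theorem 2.}

\pp{2.2} We first prove that $\deg F\leq D\cdot C$.

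In case (0.2), the uncountable set $f(C)$ contains a point $x$ with
$\eps(L;x)\geq1$, by (1.1.2) or (1.1.3). Apply Proposition 4 with $M=L$.

In case (0.1), put $s=(4n+4)k$ and $M=2K_X+m_sL$. Since $K_X+(n+1)L$ is nef and
$m_s>2n+2$, the divisor $M$ is ample. By (2.1.1) and (1.1.1), $\eps(M;x)\geq s$
for every $x$. Proposition 4 gives
\begin{equation*}
  \deg F\leq K_X\cdot C+\frac{1}{2k}M\cdot C
   =\Bigl(1+\frac1k\Bigr)K_X\cdot C+\frac{m_s}{2k}\,L\cdot C. \tag{2.2.1}
\end{equation*}
As $n\geq2$, we have $3n+2s-1\leq15nk$. The inequality $\binom an\leq(ea/n)^n$
and $15e<41$ then give $m_s\leq2+(41k)^n\leq2(41k)^n$. So
$m_s/2k\leq41^nk^{n-1}$, as required.

\pp{2.3} Next we prove nefness. Let $f:C\to X$ be a curve, and let
$E_1,\dots,E_l$ be the semistable quotients of the Harder--Narasimhan filtration
of $f^*\Omega_X$. Those of negative slope make up a quotient bundle of
$f^*\Omega_X$, possibly zero. Its dual is a subbundle $F\subset f^*T_X$.

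The bundle $f^*\Omega^p_X$ has a filtration with quotients
$\bigwedge^{p_1}E_1\tens\dots\tens\bigwedge^{p_l}E_l$, where $\sum p_i=p$ and
$0\leq p_i\leq\rk E_i$. Each of these is semistable, of slope
\[
  \sum_ip_i\,\mu(E_i)\geq\sum_{\mu(E_i)<0}\deg E_i=-\deg F\geq-D\cdot C .
\]
A quotient line bundle of $f^*\Omega_X^p$ receives a nonzero map from one of
them, so its degree is at least $-D\cdot C$. Thus $\Omega_X^p\tw D$ is nef for all
$p$. The last assertion follows from
$\bigwedge^pT_X\tens\Ocal_X(K_X)\cong\Omega_X^{n-p}$. \qed

\vspace{8pt}

\noindent{\bf Proof of Corollary 3.}

\pp{2.4} Take $k=\lceil\kappa^{1/n}\rceil$ in (0.1), so that
$\kappa^{1/n}\leq k\leq2\kappa^{1/n}$. Since $K_X\cdot C\leq\kappa\,L\cdot C$,
\[
  (D-K_X)\cdot C\leq\Bigl(\frac{\kappa}{k}+41^nk^{n-1}\Bigr)L\cdot C
   \leq(1+41^n2^{n-1})\,\kappa^{1-1/n}\,L\cdot C .
\]
The constant in parentheses is at most $82^n$. This proves the first assertion.

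Now let $F\subset f^*T_X$ be the saturation of the subsheaf generated by the
global sections, and let $p=\rk F$. Then $F$ contains $\Ocal_C^{\,p}$, and the
quotient is a torsion sheaf of length $\deg F$. Hence
$h^0(C,f^*T_X)=h^0(C,F)\leq n+\deg F$. \qed

\vspace{8pt}

\noindent{\bf Proof of Theorem 1, part 1.}

\pp{2.5} Put $w=\lambda_1-\lambda_n$. Let $p_1,\dots,p_w$ be the lengths of the
columns of the Young diagram of $(\lambda_1-\lambda_n,\dots,
\lambda_{n-1}-\lambda_n,0)$. Then $\Sch^\lambda\Omega_X$ is a direct summand of
\[
  \Omega_X^{p_1}\tens\dots\tens\Omega_X^{p_w}\tens\Ocal_X(\lambda_nK_X).
\]
So for $D$ as in Theorem 2,
\begin{equation*}
  \Sch^\lambda\Omega_X\tw{wD-\lambda_nK_X}\quad\text{is nef.} \tag{2.5.1}
\end{equation*}
In case (0.1) the coefficient of $K_X$ in this twist is
$c_k=\lambda_1-2\lambda_n+w/k$. Choose $k$ with $c_k\leq c$, and add the nef
\Q-divisor $(c-c_k)(K_X+(n+1)L)$ to the twist. We obtain the assertion for every
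\[
  m\geq w\cdot41^nk^{n-1}+(c-c_k)(n+1).
\]
This proves part 1. \qed

\vspace{4pt}

In case (0.2), (2.5.1) gives nefness with $c=\lambda_1-2\lambda_n$ and
$m=(2n+2)w$, as stated in the introduction.


\section{Examples}

{\bf (3.1) Double planes, and the proof of Theorem 1, part 2.}
Let $S\to\PP^2$ be the double cover branched along a smooth curve of degree $2a$.
Let $H$ be the pull-back of a line, and $R\subset S$ the ramification curve. Then
\[
  H^2=2,\qquad R\sim aH,\qquad K_S\sim(a-3)H .
\]
The covering involution acts on $\Omega_S|_R$. Its two eigenbundles are the
conormal bundle $\Ocal_R(-R)$, of degree $-2a^2$, and $\omega_R$, of degree
$2a(2a-3)$.

Let $A$ be an abelian variety of dimension $n-2$, and put $X=S\times A$. Let $L$
be the sum of the pull-backs of $H$ and of a very ample divisor on $A$ (for
$n=2$, take $L=H$). Put $C=R\times\{0\}$. We have $L\cdot C=2a$,
$K_X\cdot C=2a(a-3)$, and
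\[
  \Omega_X|_C=\Ocal_R(-R)\oplus\Ocal_R^{\,n-2}\oplus\omega_R .
\]
The weight space of weight $\lambda$ for this splitting is a direct summand of
$\Sch^\lambda\Omega_X|_C$, isomorphic to
$\Ocal_R(-\lambda_1R)\tens\omega_R^{\lambda_n}$. Suppose that
$\Sch^\lambda\Omega_X\tw{cK_X+mL}$ is nef. Taking the degree of this summand and
dividing by $2a$, we find
\[
  -a\lambda_1+(2a-3)\lambda_n+c(a-3)+m\geq0,
\]
that is,
\begin{equation*}
  m\geq a(\lambda_1-2\lambda_n-c)+3(\lambda_n+c). \tag{3.1.1}
\end{equation*}
If $c<\lambda_1-2\lambda_n$, the right side tends to infinity with $a$. This
completes the proof of Theorem 1. Note that $|L|$ is base-point-free in these
examples. \qed

\pp{3.2} {\bf Normal bundles of rational curves.}
Let $C\cong\PP^1$ be a smooth curve in $X$, with normal bundle
$\Ocal(\nu_1)\oplus\dots\oplus\Ocal(\nu_{n-1})$. Put
\[
  \delta(\nu)=2\sum_{\nu_i>0}\nu_i+\sum_{\nu_i\leq0}\nu_i .
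\]
Let $F\subset T_X|_C$ be the inverse image of the sum of the positive summands.
Then $\deg F=2+\sum_{\nu_i>0}\nu_i$ and $K_X\cdot C=-2-\sum\nu_i$, so that
$\deg F-K_X\cdot C=\delta(\nu)+4$.

Assume that $L\cdot C=1$. Corollary 3 and Theorem 2 give
\begin{align*}
  \delta(\nu)&\leq82^n\max\{1,K_X\cdot C\}^{1-1/n}
      &&\text{for $L$ ample},\\
  \delta(\nu)&\leq2n-2&&\text{for $L$ ample and base-point-free}.
\end{align*}
Conversely:

\begin{Proposition}
  Let $\nu_1,\dots,\nu_{n-1}$ be integers with $\delta(\nu)\leq n-2$. Then there
  exist a smooth projective $n$-fold $X$, an ample base-point-free divisor $L$,
  and a smooth rational curve $C\subset X$ with $L\cdot C=1$ and normal bundle
  $\bigoplus\Ocal(\nu_i)$.
\end{Proposition}

\noindent{\bf Proof of Proposition 5.}

\pp{3.3} {\bf Claim:} Let $h,q\geq1$, and let $d_1,\dots,d_h$ and
$b_1,\dots,b_q$ be positive integers with the same sum $d$. Then there is an
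exact sequence on $\PP^1$
\[
  0\lra\bigoplus_{\sigma=1}^q\Ocal(-b_\sigma)\overset{\phi}{\lra}\Ocal^{\,h+q}
  \overset{\psi}{\lra}\bigoplus_{\rho=1}^h\Ocal(d_\rho)\lra0 .
\]

This is known, in the language of dual minimal bases; see \cite{ddmv}. We
include a proof by the ``zigzag'' matrices of that paper.

\vspace{4pt}

\emph{Proof of (3.3):} Form a sequence $t_1\leq\dots\leq t_{h+q}$ from $t_1=0$,
$t_{h+q}=d$, the $h-1$ proper partial sums of the $d_\rho$, and the $q-1$ proper
partial sums of the $b_\sigma$. Ties are ordered arbitrarily. We get indices
\[
  1=i_0<\dots<i_h=h+q,\qquad 1=j_0<\dots<j_q=h+q,
\]
with $t_{i_\rho}-t_{i_{\rho-1}}=d_\rho$ and
$t_{j_\sigma}-t_{j_{\sigma-1}}=b_\sigma$. Every index strictly between $1$ and
$h+q$ occurs in exactly one of the two lists. With homogeneous coordinates
$x,y$, put
\begin{align*}
  \psi_{\rho l}&=x^{t_l-t_{i_{\rho-1}}}\,y^{t_{i_\rho}-t_l}
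     &&\text{for } i_{\rho-1}\leq l\leq i_\rho,\\
  \phi_{l\sigma}&=(-1)^l\,x^{t_{j_\sigma}-t_l}\,y^{t_l-t_{j_{\sigma-1}}}
     &&\text{for } j_{\sigma-1}\leq l\leq j_\sigma,
\end{align*}
and let all other entries be zero.

Consider the intersection of the integer intervals $[i_{\rho-1},i_\rho]$ and
$[j_{\sigma-1},j_\sigma]$. It has no interior element, since that index would be
in neither list. It is not a single element, since that index would be in both
lists and would differ from $1$ and $h+q$. So it is empty or consists of two
consecutive indices. On it, $\psi_{\rho l}\phi_{l\sigma}$ is $(-1)^l$ times a
monomial independent of $l$. Hence $\psi\phi=0$.

The columns $i_1,\dots,i_h$ of $\psi$ form a triangular matrix of determinant
$x^d$, and the columns $i_0,\dots,i_{h-1}$ form one of determinant $y^d$. So
$\psi$ has rank $h$ everywhere. In the same way $\phi$ has rank $q$ everywhere,
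and the sequence is exact. \qed

\pp{3.4} Let $a_1,\dots,a_p$ be the positive numbers among the $\nu_i$. Write
the remaining ones as $1-b_1,\dots,1-b_q$, so that $b_\sigma\geq1$ and
$p+q=n-1$. We have $q\geq1$, since otherwise $\delta(\nu)\geq2n-2$. Put
\[
  e_0=n-\delta(\nu),\qquad e_i=2a_i\quad(1\leq i\leq p).
\]
All the $e_i$ are at least $2$. From $\delta(\nu)=2\sum a_i+q-\sum b_\sigma$ we
get $\sum_{i=0}^p(e_i-1)=\sum b_\sigma$.

Let $\ell\subset\PP^{n+1}$ be a line. Its normal bundle is $\Ocal(1)^n$. By (3.3)
with $h=p+1$, twisted by $\Ocal(1)$, there is a surjection
\begin{equation*}
  N_{\ell/\PP^{n+1}}\lra\bigoplus_{i=0}^p\Ocal(e_i)\qquad\text{with kernel}\quad
  \bigoplus_{\sigma=1}^q\Ocal(1-b_\sigma). \tag{3.4.1}
\end{equation*}
Choose forms $g_0,\dots,g_p$ of degrees $e_0,\dots,e_p$ which vanish on $\ell$,
and whose differentials along $\ell$ are the components of (3.4.1). We may add
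to $g_i$ a general section of $\I_\ell^2(e_i)$. These sections have no common zero
outside $\ell$, because $e_i\geq2$. By Bertini's theorem the hypersurfaces
$\{g_i=0\}$ are then smooth and cross normally outside $\ell$. The same is true
along $\ell$, by the surjectivity of (3.4.1).

Put $V=\{g_0=0\}$ and $Y=\{g_0=\dots=g_p=0\}$. Both are smooth, $V$ is
irreducible of dimension $n$, and $N_{\ell/Y}=\bigoplus\Ocal(1-b_\sigma)$.

\pp{3.5} Let $X$ be defined in the total space of $\bigoplus_{i=1}^p\Ocal_V(a_i)$
by the equations
\[
  z_i^2=g_i,\qquad1\leq i\leq p
\]
(so $X=V$ if $p=0$). It is finite over $V$, and it is smooth because the branch
divisors are smooth and cross normally. Every component of $X$ maps onto $V$,
and there is just one point of $X$ over a point of $\ell$. Hence $X$ is
connected. The pull-back $L$ of a hyperplane is ample and base-point-free.

The involution $z\mapsto-z$ has fixed locus $\{z=0\}\cong Y$, and it gives a
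splitting
\[
  T_X|_Y=T_Y\oplus\bigoplus_{i=1}^p\Ocal_Y(a_i).
\]
Let $C\subset X$ be the copy of $\ell$ in this fixed locus. Then $L\cdot C=1$,
and
\[
  N_{C/X}=N_{\ell/Y}\oplus\bigoplus_{i=1}^p\Ocal(a_i)
         =\bigoplus_{i=1}^{n-1}\Ocal(\nu_i).
\]
This proves Proposition 5. \qed


\end{document}
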